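\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=30mm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\er}{\mathfrak{e}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{The closure of the set of Neumann Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

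\begin{document}

\begin{abstract}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded Lipschitz domain. We determine all self-adjoint operators in $L^2(\Omega)$ that are strong resolvent limits of Neumann Laplacians on open subsets of $\Omega$. They are exactly the generators of conservative Markov semigroups whose waves propagate with speed at most one. If such an operator has compact resolvent, it is also a norm resolvent limit. No assumption is made on the perforations. We further show that every sequence of Neumann problems has a subsequence converging weakly to a Markov model with hidden variables and finite propagation speed, and that every such model occurs after a linear change of time. These results give a Neumann counterpart of the Dal Maso--Mosco theory of relaxed Dirichlet problems.
\end{abstract}

\keywords{homogenization; perforated domain; Neumann sieve; resolvent convergence; Dirichlet form; finite propagation speed}
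\subjclass{35B27, 31C25, 47A55, 49J45}

\maketitle
\tableofcontents

\section{Introduction}

If one removes a complicated closed set from a domain and imposes Neumann conditions on the new boundary, the Laplacian may become close to an operator of a quite different kind. The best known instance is the \emph{Neumann sieve}, a thin wall with many passages, which behaves like a $\delta'$-interaction. This paper is about the complete list of operators that can be produced by perforation.

\subsection{State of art}

For Dirichlet conditions the list was found by Dal Maso and Mosco \cite{DM87}. Every sequence of domains has a subsequence along which the Dirichlet Laplacians converge to $-\Delta+\mu$, with a measure $\mu$ vanishing on sets of zero capacity, and every such $\mu$ occurs.

For Neumann conditions, the results known to us concern particular classes of perforations. Sieves with straight periodic passages were treated by Del Vecchio \cite{DV87}. Khrabustovskyi \cite{Kh24} proved norm resolvent convergence to a $\delta'$-interaction, with a rate, for general passages having a non-concentrating property. Cortesani \cite{Co97} and Dal Maso, Franzina and Zucco \cite{DFZ18} found all limits for sets concentrating on a fixed hypersurface: they are $\delta'$-interactions whose coefficient is a measure. Non-local interface conditions were obtained by Exner and Khrabustovskyi \cite{EK25}, but with manifolds in place of Euclidean domains.

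Holes spread through the volume give divergence form operators if the domain stays well connected \cite{CSJP79}. Otherwise they can give multicomponent systems and equations with memory, as discovered by Khruslov; see \cite{MK06}. Conditions under which the limit is again a Neumann problem are given in \cite{CD97,BV00,Gi02}.

The closest result in spirit is due to Camar-Eddine and Seppecher \cite{CS02}. For $n\ge3$ they identified the closure of the functionals $\int b|\nabla u|^2$ with the class of Dirichlet forms vanishing on constants. Their construction uses arbitrarily large conductivities $b$. A perforation can only lower the conductivity, and the answer is then different.

\subsection{Our goals}

Starting from \cite{Kh24}, we ask two questions. Which self-adjoint operators, besides $\delta'$-interactions, can be approximated by Neumann Laplacians, strongly or in norm? And what is the general form of the limit for an arbitrary sequence of domains?

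\subsection{Sketch of main results}

Every Neumann Laplacian has two properties that survive in the limit. Its heat semigroup preserves positivity and constants, and its waves travel with speed at most one. Theorem~\ref{th1} says that for $n\ge3$ \emph{there is no other restriction} on a self-adjoint limit in $L^2(\Omega)$. The operator need not be given by a differential expression, and smooth functions need not be dense in its form domain. Theorem~\ref{th2} improves the convergence to norm resolvent convergence when the limit has compact resolvent.

In general the resolvents converge only weakly, and the limit is not a resolvent. Theorem~\ref{th3} shows that it is always the compression of the resolvent of an operator with the same two properties, acting on a measure space lying over $\Omega$. Conversely, for $n\ge3$ all these operators occur up to a constant factor.

The converse statements are proved as follows. We take finitely many solutions $U=(U_1,\dots,U_m)$ of the limit problem and use their values as extra coordinates. The abstract equations become a balance law for matrix-valued measures on $\R^n\times\R^m$. After smoothing, this law can be reproduced by a bundle of thin rods joined by narrow tubes. Rods waste a fixed proportion of the volume, so they do not reach speed one. The sharp constant comes from a dichotomy. Where the fluxes of $U_1,\dots,U_m$ span $\R^n$, the map $U$ is approximately differentiable, and a single bulk conductor suffices. Elsewhere the fluxes are parallel to a hyperplane, and a stack of plates carries them without loss of volume.

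Three matters are not settled here: the converse statements for $n=2$, the exact description of weak limits without a change of time, and rates of convergence.

\subsection{Structure of the paper}

Section~\ref{sec:2} contains the statements. The balance law is derived in Section~\ref{sec:3}, and the domains are built in Section~\ref{sec:4}. The theorems are proved in Section~\ref{sec:5}. Section~\ref{sec:6} gives examples.

\section{Setting of the problem and main results}\label{sec:2}

\subsection{The operators $\A_\omega$}

Let $\Omega\subset\R^n$ be a bounded Lipschitz domain. Functions are real-valued, and $L^2$-functions on subsets of $\R^n$ are extended by zero. For a bounded open set $\omega$, not necessarily connected, let $\A_\omega$ be the operator in $L^2(\omega)$ associated with the form $\int_\omega|\nabla u|^2\d x$ on $H^1(\omega)$. We put
\[
R_\omega(\lambda)f=(\A_\omega+\lambda)^{-1}(f|_\omega),\qquad \lambda>0 .
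\]

\subsection{Markov operators of finite speed}

Let $(X,\m)$ be a finite measure space. A self-adjoint operator $\A\ge0$ in $L^2(X,\m)$ is called \emph{Markov} if $e^{-t\A}$ preserves positivity and $e^{-t\A}1=1$ for all $t>0$. Given a measurable map $\pi:X\to\Omega$, we say that $\A$ has \emph{speed at most $v$} if
\begin{equation}\label{speed}
(\cos(t\sqrt{\A})u,w)=0\quad\text{for } v|t|<\dist(E,F)
\end{equation}
whenever $E,F\subset\Omega$ are Borel sets, $u=0$ outside $\pi^{-1}(E)$ and $w=0$ outside $\pi^{-1}(F)$. For operators in $L^2(\Omega)$ we always take $\pi(x)=x$.

A \emph{model over $\Omega$} is a quadruple $\mathfrak M=(X,\m,\pi,\A)$ in which $\A$ is Markov and the image measure $\pi_\#\m$ does not exceed Lebesgue measure. Its resolvent is the operator in $L^2(\Omega)$ defined by
\[
(R_{\mathfrak M}(\lambda)f,g)=\big((\A+\lambda)^{-1}(f\circ\pi),\,g\circ\pi\big)_{L^2(X,\m)} .
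\]
The fibre $\pi^{-1}(x)$ describes the different microscopic states available at the point $x$.

\subsection{Main results}

\begin{theorem}\label{th1}
Let $n\ge3$, and let $\A\ge0$ be a self-adjoint operator in $L^2(\Omega)$. The following are equivalent.
\begin{enumerate}
\item[(i)] There are open sets $\omega_j\subset\Omega$ such that $R_{\omega_j}(1)\to(\A+1)^{-1}$ strongly.
\item[(ii)] $\A$ is Markov and has speed at most $1$.
\end{enumerate}
In this case $|\Omega\setminus\omega_j|\to0$, and one can take $\omega_j\Subset\Omega$ with smooth boundary.
\end{theorem}

\begin{corollary}\label{cor1}
For $n\ge3$, condition {\rm(ii)} also characterizes the strong resolvent limits of the Neumann operators $-\dv(b\nabla\,\cdot\,)$ in $\Omega$ with scalar $b\in C^\infty(\overline\Omega)$, $0<b\le1$.
\end{corollary}

\begin{theorem}\label{th2}
Let $n\ge3$. If $\A$ satisfies {\rm(ii)} and has compact resolvent, then there are open sets $\omega_j\subset\Omega$ such that $\|R_{\omega_j}(1)-(\A+1)^{-1}\|\to0$.
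\end{theorem}

\begin{theorem}\label{th3}
{\rm(a)} Let $n\ge2$. Every sequence of open sets $\omega_j\subset\Omega$ has a subsequence such that
\begin{equation}\label{weak}
R_{\omega_j}(\lambda)\to R_{\mathfrak M}(\lambda)\quad\text{weakly, for all }\lambda>0,
\end{equation}
where $\mathfrak M$ is a model of speed at most $1$.

{\rm(b)} Let $n\ge3$. There is $v_n>0$, depending only on $n$, such that every model of speed at most $v_n$ satisfies \eqref{weak} for some open sets $\omega_j\subset\Omega$.
\end{theorem}

Part (b) is false with $v_n=1$; see Proposition~\ref{prop:half}. However, multiplying an operator by $c>0$ multiplies its speed by $\sqrt c$. The description therefore becomes exact when the unit of time is left free.

\begin{corollary}\label{cor2}
Let $n\ge3$. A family $(R(\lambda))_{\lambda>0}$ is the weak limit of $(c\A_{\omega_j}+\lambda)^{-1}$, for some constant $c>0$ and some open sets $\omega_j\subset\Omega$, if and only if it is the resolvent of a model of finite speed.
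\end{corollary}

\section{Abstract tools}\label{sec:3}

\subsection{Standard facts}\label{ss:facts}

(F1) Let $\mathfrak a$ be the form of $\A$. Suppose that for every bounded Lipschitz function $\psi$ on $\R^n$, multiplication by $e^{\psi\circ\pi}$ preserves the form domain and
\[
\mathfrak a[e^{\psi\circ\pi}u,e^{-\psi\circ\pi}u]\ge-v^2\|\nabla\psi\|^2_\infty\|u\|^2 .
\]
Then $\A$ satisfies the Davies--Gaffney estimate and hence has speed at most $v$; see \cite{Da92,Si04}. In particular $\A_\omega$ and the operators in Corollary~\ref{cor1}, which are Markov, have speed at most $1$.

(F2) For $h\in C_0[0,\infty)$, the operator $h(\A)$ is a norm limit of polynomials in $(\A+1)^{-1}$ without constant term, chosen independently of $\A$. This applies to $e^{-t\A}$ and to $\int\chi(t)\cos(t\sqrt\A)\d t$, $\chi\in C_c^\infty(\R)$. Condition \eqref{speed} can be tested with the latter operators.

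(F3) If resolvents $R_j(\lambda)$ converge weakly, for all $\lambda>0$, to the resolvent of a self-adjoint operator, then they converge strongly. Indeed, $\|R_j(\lambda)f\|^2=-\partial_\lambda(R_j(\lambda)f,f)$, and the derivatives of these convex functions of $\lambda$ converge. If moreover $(R_j(\lambda)f_j)_j$ is precompact for every bounded sequence $(f_j)$, the convergence is in norm.

\subsection{The balance law}

From now on we fix $f_1,\dots,f_m\in C_c^\infty(\Omega)$ and $\lambda_1,\dots,\lambda_m>0$, and write $f=(f_k)$, $\Lambda=\operatorname{diag}(\lambda_k)$. For a model $\mathfrak M$ let
\[
U_k=(\A+\lambda_k)^{-1}(f_k\circ\pi),\qquad \nu=(\pi,U)_\#\m .
\]
Since $|U_k|\le\|f_k\|_\infty/\lambda_k$, the map $U$ takes values in a compact subset of a fixed open ball $B\subset\R^m$ centred at $0$. Points of $\R^n\times\R^m$ are written $p=(x,y)$. Divergences of matrices are taken row by row, and inequalities between symmetric matrices or matrix measures are meant in the sense of quadratic forms.

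\begin{lemma}\label{lem:balance}
Let $\mathfrak M$ have speed at most $v>0$. There are $\sigma\in L^2(\nu;\R^{m\times n})$ and a finite symmetric $m\times m$ matrix measure $S$, compactly supported in $\overline\Omega\times B$, such that
\begin{equation}\label{balance}
-\dv_x(\sigma\nu)-\dv_yS=(f(x)-\Lambda y)\nu\quad\text{in }\R^{n+m},\qquad S\ge v^{-2}\sigma\sigma^T\nu .
\end{equation}
\end{lemma}

\begin{proof}
By positivity there is a symmetric measure $k_t$ on $\R^{n+m}\times\R^{n+m}$ with
\[
\iint\varphi(p)\psi(p')\d k_t=\big(\varphi(\pi,U),e^{-t\A}\psi(\pi,U)\big).
\]
Both its marginals equal $\nu$.

Let $e\in\R^n$ be a unit vector, $g=e\cdot\pi$ and $u=\varphi(\pi,U)$. The entire function $F(z)=(e^{izg}\cos(s\sqrt\A)e^{-izg}u,u)$ is bounded by $\|u\|^2$ on $\R$. Split $X$ into the finitely many sets $\{j\eta\le g<(j+1)\eta\}$. Then \eqref{speed} gives $|F(z)|\le C_\eta e^{(v|s|+2\eta)|z|}$, so $F$ has exponential type at most $v|s|$. Bernstein's inequality \cite[Chapter~11]{Bo54} yields $|F^{(l)}(0)|\le(v|s|)^l\|u\|^2$. Now $e^{-t\A}$ is the average of $\cos(s\sqrt\A)$ against the centred Gaussian of variance $2t$. Taking $l=2$, and then $l=4$ and $\varphi=1$, we get
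\begin{equation}\label{moments}
\iint(e\cdot(x'-x))^2\varphi(p)\varphi(p')\d k_t\le2v^2t\int\varphi^2\d\nu,\qquad\iint|x'-x|^4\d k_t\le Ct^2 .
\end{equation}
Also $\iint|y'-y|^2\d k_t\le2t\sum_k(\A U_k,U_k)$. Hence the non-negative matrix measures
\[
G_t=\frac1{2t}\iint\!\int_0^1(p'-p)\otimes(p'-p)\,\delta_{p+a(p'-p)}\d a\d k_t
\]
are bounded. Let $G$ be a weak limit point as $t\to0$. By \eqref{moments}, pairs with $|x'-x|>\eta$ contribute $O(t)$ to $G_t$, so $G$ is compactly supported in $\overline\Omega\times B$. For smooth $\varphi$, the $y_k$-component of $\int\mathrm dG_t\nabla\varphi$ equals $t^{-1}((1-e^{-t\A})U_k,\varphi(\pi,U))$. In block notation this gives
\[
-\dv_xG^{yx}-\dv_yG^{yy}=(f-\Lambda y)\nu .
\]
By \eqref{moments} and the Cauchy--Schwarz inequality, $t^{-1}\iint|x'-x|^2|p'-p|\d k_t\to0$. So in $\int\varphi^2\d(e\cdot G_t^{xx}e)$ we may replace $\varphi^2$ by $\varphi(p)\varphi(p')$, and we obtain $G^{xx}\le v^2\nu I$. Thus $G$ stays non-negative when $G^{xx}$ is replaced by $v^2\nu I$. It follows that $G^{yx}=\sigma\nu$ for some $\sigma$, and the Schur complement gives the inequality for $S=G^{yy}$.
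\end{proof}

\subsection{Approximate differentiability}

Now let $X=\Omega$, let $\m$ be Lebesgue measure, $\pi(x)=x$ and $v=1$. Then $\nu$ lives on the graph of $U$, and $\sigma$ is a function of $x$. Write
\[
S=H(x)\nu+S^\perp,\qquad S^\perp\perp\nu,\quad S^\perp\ge0,\quad H\ge\sigma\sigma^T .
\]
The compactness argument in the next proof is that of Allard's strong constancy lemma \cite{Al86}; see also \cite{DR16}. Divergence constraints on images of Dirichlet forms were used for another purpose in \cite{EM25}.

\begin{lemma}\label{lem:diff}
At almost every point where $\rank\sigma=n$, the map $U$ has an approximate gradient $\xi\in\R^{m\times n}$. Moreover $H=\sigma\xi^T$, and $\sigma=\xi a$ with a symmetric matrix $0<a\le I$.
\end{lemma}

\begin{proof}
Almost every $x_0$ is a Lebesgue point of $U$, of $H$, and of $\sigma$ in $L^2$. By differentiation of measures we may also assume that
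\[
|S|(\{|x-x_0|<h\})=O(h^n),\qquad |S^\perp|(\{|p-(x_0,U(x_0))|<h\})=o(h^n).
\]
Fix such a point at which $\sigma_0=\sigma(x_0)$ has rank $n$. For $c_h\in\R^m$ put $U_h(x)=(U(x_0+hx)-c_h)/h$ on the unit ball $D\subset\R^n$. Let $\psi\in C^\infty(\R^m)$ be bounded with bounded gradient. Testing \eqref{balance} with $h\zeta(\frac{x-x_0}h)\psi(\frac{y-c_h}h)$, $\zeta\in C_c^\infty(D)$, gives
\begin{equation}\label{blow}
\sigma_0\nabla(\psi(U_h))=\gamma_h+o(1)\ \text{ in }H^{-1}(D),\qquad \gamma_h(\zeta)=h^{-n}\!\int\zeta\Big(\frac{x-x_0}h\Big)\d S\,\nabla\psi\Big(\frac{y-c_h}h\Big).
\end{equation}
The measures $\gamma_h$ have mass at most $C\|\nabla\psi\|_\infty$. Since $\sigma_0$ is injective, $\nabla(\psi(U_h))$ is precompact in $W^{-1,q}(D)$ as $h\to0$, for $1<q<n/(n-1)$. Hence $\psi(U_h)$ is precompact in $L^q(D)$. Its limit points have total variation at most $C\|\nabla\psi\|_\infty$.

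First let $c_h$ be the vector of medians of $U$ on $x_0+hD$, and take $\psi(y)=\arctan(y_k/L)$. The limit points have median zero, so the Poincar\'e inequality in $BV$ gives
\begin{equation}\label{tight}
\limsup_{h\to0}|\{|U_h|>L\}|\le C/L .
\end{equation}
It follows that $|c_h-c_{h/2}|\le Ch$ for small $h$. As $c_h\to U(x_0)$, we get $|c_h-U(x_0)|\le Ch$. So \eqref{tight} also holds with $c_h=U(x_0)$, and we use this choice from now on.

The family $U_h$ is then precompact for convergence in measure. Let $W$ be a limit point. For $\psi\in C_c^\infty$ the contribution of $S^\perp$ to $\gamma_h$ vanishes in the limit, and \eqref{blow} becomes
\[
\sigma_0\nabla(\psi(W))=H(x_0)(\nabla\psi)(W).
\]
Letting $\psi$ approach the coordinate functions, with bounded gradients, we see that $W$ is Lipschitz and $\sigma_0\nabla W^T=H(x_0)$. Thus $W=\xi x+w$, where $\xi$ is uniquely determined. The set of possible constants $w$ is bounded by \eqref{tight}. If $w$ arises along $h_j$, then $2w$ arises along $h_j/2$. Hence $w=0$, which is approximate differentiability.

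Finally, $\sigma\xi^T=\xi\sigma^T$ and the injectivity of $\sigma$ imply $\xi=\sigma M$ with $M$ symmetric. From $H=\sigma M\sigma^T\ge\sigma\sigma^T$ we get $M\ge I$. Take $a=M^{-1}$.
\end{proof}

\section{Auxiliary constructions and estimates}\label{sec:4}

For a bounded open set $O$, let $\U(O)$ be the weak closure in $L^2(\R^n;\R^m)$ of the bounded set
\[
\big\{(R_\omega(\lambda_k)f_k)_{k=1}^m:\ \omega\subset O\text{ open}\big\}.
\]
Our task is to construct elements of $\U(O)$. Distances to this set are taken in $L^2$.

\subsection{Conductivities made of sieves}

The first lemma is a form of classical periodic homogenization.

\begin{lemma}\label{lem:sieve}
Let $b$ be a measurable symmetric matrix on $O$ with $cI\le b\le I$, $c>0$. Let $R^b(\lambda)$ be the resolvent for the form $\int_Ob\nabla u\cdot\nabla u$ on $H^1(O)$. There are compact null sets $\Sigma_j\subset O$ with $R_{O\setminus\Sigma_j}(\lambda)\to R^b(\lambda)$ strongly. If $O$ is the interior of a finite union of closed cubes of a grid, the convergence can be achieved in norm.
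\end{lemma}

\begin{proof}
The resolvent $R^b$ is strongly continuous under a.e.\ convergence of uniformly elliptic coefficients, and norm continuous if $H^1(O)\subset L^2(O)$ is compact. By Vitali's covering theorem we may therefore assume the following. One has $b=I$ outside finitely many disjoint closed cubes $Q\subset O$, and on each $Q$, in coordinates parallel to its edges, $b=\operatorname{diag}(b_1,\dots,b_n)$ with constants $b_d\in(0,1)$.

Put equal central cubic windows on the faces $z_d=0$ and $z_d=1$ of $(0,1)^n$. Let $\chi_d$ minimize the Dirichlet integral among functions equal to $0$ and $1$ on these windows. The minimum is continuous in the window size, with limits $0$ and $1$ at the two extremes. Choose the size so that it equals $b_d$. By reflection symmetry, and by testing with $z_d-\chi_d$,
\[
\int\nabla\chi_d=b_de_d,\qquad\int\nabla\chi_d\cdot\nabla\chi_{d'}=b_d\delta_{dd'} .
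\]
Extend $\chi_d-z_d$ periodically. By symmetry again, it has no jumps across any windows, and $\chi_d$ is harmonic with Neumann conditions on the remaining parts of the faces.

Divide each $Q$ into cells of side $s$. Let $\Sigma_s$ consist of the closed faces between cells, with the open windows removed. Let $u_s$ be bounded in $H^1(O\setminus\Sigma_s)$ and $u_s\rightharpoonup u$ in $L^2$. We use the Poincar\'e and trace inequalities on pairs of adjacent cells. They show that $u_s$ is within $O(s)$ in $L^2(Q)$ of its cell means, that these means have bounded difference quotients, and that $\int_{\Sigma_s}[u_s]^2\le Cs$. Thus $u_s\to u$ in $L^2(Q)$. Also $|\int u\dv\psi|\le C\|\psi\|_{L^2}$ for test fields $\psi$, so $u\in H^1(O)$.

For $\psi\in C_c^\infty(\operatorname{int}Q;\R^n)$ put $\psi_s=\sum_d\psi_d(\nabla\chi_d)(x/s)$. Integration by parts gives
\[
\int_Q|\nabla u_s|^2\ge2\int_Q\nabla u_s\cdot\psi_s-\int_Q|\psi_s|^2\to2\int_Qb\nabla u\cdot\psi-\int_Qb\psi\cdot\psi .
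\]
Hence $\liminf\int_O|\nabla u_s|^2\ge\int_Ob\nabla u\cdot\nabla u$. For $u\in H^1(O)\cap C^\infty(O)$ the matching upper bound is given by $u+s\zeta\sum_d\partial_du\,(\chi_d-z_d)(x/s)$, with cut-off functions $\zeta$ increasing to $1$ inside the cubes. So the minimizers defining the resolvents converge weakly, and (F3) completes the proof.
\end{proof}

\begin{corollary}\label{cor:res}
Let $0\le b\le I$ and $\|\varphi\|_b^2=\int_O(b\nabla\varphi\cdot\nabla\varphi+\varphi^2)$. If $V\in H^1(O;\R^m)$ and
\[
\Big|\int_O\nabla V\,b\nabla\varphi+(\Lambda V-f)\varphi\Big|\le\eps\|\varphi\|_b\qquad\text{for all }\varphi\in H^1(O),
\]
then $\dist(V,\U(O))\le C\eps$, where $C$ depends only on $\Lambda$.
\end{corollary}

\begin{proof}
Replacing $b$ by $(1-\eta)b+\eta I$ changes $\eps$ by $O(\eta^{1/2})$. So $V$ is within $C\eps+O(\eta^{1/2})$ of the exact solution for this coefficient, which belongs to $\U(O)$ by Lemma~\ref{lem:sieve}.
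\end{proof}

\subsection{Multicomponent systems}

In the rest of this section $n\ge3$. Let $\square=(-\frac12,\frac12)^n$, and define the cross
\[
C_r=\{z\in\square:\ |z_i|<r\text{ for at least }n-1\text{ indices }i\}.
\]
Fix $r\in(0,\frac18]$ and put $\tau=r^{n-1}$. A \emph{component} consists of an open set $\Omega_k\subset O$ with $|\partial\Omega_k|=0$, a potential $V_k\in C^1(\R^n;\R^m)$ with $V_k(\Omega_k)\subset B$, a flux $J_k\in C_c^\infty(\Omega_k;\R^{m\times n})$, and a shape $Y_k\subset\square$ of volume $\theta_k>0$. There are three types, each with an error $\er_k$.
\begin{itemize}
\item \emph{Bulk.} Here $Y_k=\square\setminus\overline{C_r}$, a measurable symmetric matrix $0\le A_k\le I$ is given, and
\[
\er_k=\int_{\Omega_k}\big(\tau^{-1}|J_k-\nabla V_kA_k|^2+\tau|\nabla V_k|^2\big)\d x .
\]
\item \emph{Rod of direction $d$.} Here $Y_k=\{z\in\square:z_i\in I_i\text{ for }i\ne d\}$ with open intervals $I_i\Subset(-\frac12,\frac12)$. Only the $d$-th column $j_k$ of $J_k$ is non-zero. A function $0\le\beta_k\le\theta_k$ is given, and $\er_k=\int_{\Omega_k}|j_k-\beta_k\partial_dV_k|^2/\beta_k$, with $0/0=0$.
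\item \emph{Pocket.} Here $Y_k\Subset\square$ is an open cube, $J_k=0$ and $\er_k=0$.
\end{itemize}
A \emph{system} is a finite family of components such that $\overline{Y_k}\cap\overline{Y_l}=\emptyset$ whenever $k\neq l$ and $\Omega_k\cap\Omega_l\ne\emptyset$, together with continuous functions $c_{kl}=c_{lk}\ge0$ on $\R^n$. Summing over the components present at $x$, that is, those with $x\in\Omega_k$, we define measures on $B$:
\[
\p_x=\sum_k\theta_k\delta_{V_k(x)},\qquad
\q_x=\sum_k\Big(-\dv J_k+\sum_lc_{kl}(V_k-V_l)\Big)(x)\,\delta_{V_k(x)},
\]
\[
\mu_x=\q_x+(\Lambda y-f(x))\p_x .
\]
They describe the mass, the outflow, and the failure of the equation. Put $\theta(x)=\p_x(B)$ and $\overline V(x)=\int y\d\p_x$. Let $\|\mu\|_*=\sup\{|\int\varphi\d\mu|:|\varphi|\le1,\ |\nabla\varphi|\le1\}$. The \emph{defect} of the system is
\[
\df=\sum_k\er_k+\int_{\{\theta>0\}}\Big(\|\mu_x\|_*+\frac{|\mu_x(B)|^2}{\theta(x)}\Big)\d x .
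\]

The idea of joining interpenetrating periodic sets by thin bridges is Khruslov's \cite{MK06}. What matters below is that the constant is independent of the number of components, and that $\mu_x$ has to be small only in a weak norm.

\begin{proposition}\label{prop:sys}
One has $\dist(\overline V,\U(O))\le C\df^{1/2}$, where $C$ depends only on $n$, $m$, $\Lambda$ and $B$.
\end{proposition}

\begin{proof}
\emph{Step 1: periodic fluxes.} There is a periodic matrix field $K$ with divergence-free rows and mean $I$, such that
\begin{equation}\label{K}
K=0\text{ on }C_r,\qquad K=(1+O(\tau))I\text{ on }\square\setminus C_{2r},\qquad|K|\le C(n).
\end{equation}
To build its first row, start with the field equal to $e_1$ where $\max_{i\ne1}|z_i|>2r$, and to $0$ elsewhere. For each $j\ne1$ choose $i\notin\{1,j\}$. In the region $\{|z_j|>2r,\ |z_l|<2r\text{ for }l\ne j\}$ replace $e_1$ by $(\partial_i\Psi)e_1-(\partial_1\Psi)e_i$. Here $\Psi=z_i(1-\chi(z_1/r,z_i/r))$, and $\chi\in C_c^\infty((-2,2)^2)$ equals $1$ on $[-1,1]^2$. This changes neither the divergence nor the mean. Finally, divide by $1-(4r)^{n-1}$. The other rows are similar.

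Put $K_k=K$ for bulk components, $K_k=\theta_k^{-1}1_{Y_k}e_d\otimes e_d$ for rods, and $K_k=0$ for pockets.

\emph{Step 2: the medium.} Fix $\eta>0$ and consider the cells $q=x_q+s\square$, $x_q\in s\Z^n$. Terms $o(1)$ refer to $s\to0$. They, and the terms $O(\eta^{1/2})$, may depend on the system. Let $O_{k,s}$ be the interior of the union of the sets $x_q+s\overline{Y_k}$ over the cells with $\overline q\subset\Omega_k$. These sets are disjoint. On $O_{k,s}$ put $V=V_k$, and define $b$ as follows:
\begin{itemize}
\item in the bulk, $b=I$ on the copies of $C_{2r}$, and $b=(1-\tau)A_k+\tau I$ elsewhere;
\item in a rod, $b=(1-s)\beta_k\theta_k^{-1}e_d\otimes e_d+sI$;
\item in a pocket, $b=I$.
\end{itemize}

Call a cell regular if its closure meets no $\partial\Omega_k$. The other cells have total volume $o(1)$. In a regular cell with $\theta>0$, evaluate all data at $x_q$, and let $w_k$ be the coefficient of component $k$ in $\mu=\mu_{x_q}$. The vectors $w_k-\theta_k\mu(B)/\theta$ have sum zero. The Kantorovich--Rubinstein theorem, applied to each coordinate, gives $j_{kl}=-j_{lk}\in\R^m$, bounded independently of $q$ and $s$, such that
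\begin{equation}\label{KR}
w_k=\frac{\theta_k}\theta\mu(B)+\sum_lj_{kl},\qquad\sum_{k<l}|j_{kl}||V_k-V_l|\le C\|\mu\|_* .
\end{equation}
Put $c'_{kl}=|j_{kl}|/(|V_k-V_l|+\eta)$.

Only finitely many collections of shapes occur. Since $n\ge3$, the complement in $\square$ of each collection is connected, and we can join all pairs $Y_k,Y_l$, $k<l$, by thin polygonal tubes in this complement, with disjoint closures and total volume less than $\eta$. Each tube is a bi-Lipschitz image of $(0,1)^n$, with its ends on flat parts of $\partial Y_k$ and $\partial Y_l$. Let $t\in[0,1]$ be its axial coordinate, and let $b_{kl}$ be the image of the conductivity $e_1\otimes e_1$. Add the scaled tubes, with their ends, to the regular cells, and put there
\[
b=s^2(c_{kl}+c'_{kl})\,b_{kl},\qquad V=(1-t)V_k+tV_l .
\]
We obtain an open set $O_s\subset O$, a function $V\in H^1(O_s;\R^m)$, and a matrix $b$ with $0\le b\le I$ for small $s$.

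\emph{Step 3: the residual.} Let $\|\varphi\|_b\le1$ on $O_s$, and let $\varphi_{k,q}$ be the mean of $\varphi$ over $q\cap O_{k,s}$. Since $b\ge sI$ on $O_{k,s}$, the Poincar\'e and trace inequalities give
\begin{equation}\label{means}
\sum_q\int_{q\cap O_{k,s}}|\varphi-\varphi_{k,q}|^2+\sum_qs^n|\varphi^{\rm end}_{k,q}-\varphi_{k,q}|^2=O(s).
\end{equation}
Here $\varphi^{\rm end}_{k,q}$ is the mean, in tube coordinates, over any tube end attached to component $k$.

By \eqref{K} and the definition of $b$,
\[
\limsup_{s\to0}\int_{O_{k,s}}\big|(\nabla V_k\,b-J_kK_k(x/s))\,b^{-1/2}\big|^2\le C(n)\,\er_k .
\]
Indeed, for a bulk component the copies of $C_{2r}$ contribute at most $C\tau\int(|J_k|^2+|\nabla V_k|^2)$. On the rest $b\ge\tau I$, which gives the same quantity plus $C\tau^{-1}\int|J_k-\nabla V_kA_k|^2$. For rods the bound is immediate. For pockets we reset $b=sI$, which preserves \eqref{means} and makes the integral $O(s)$.

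We may thus replace $\nabla V_k\,b$ by $J_kK_k(x/s)$, at a total cost $C\df^{1/2}+o(1)$. Integration by parts and \eqref{means} give
\[
\int_{O_{k,s}}J_kK_k(x/s)\nabla\varphi=-\sum_qs^n\dv J_k(x_q)\,\varphi_{k,q}+o(1).
\]
On a tube, $\int b\nabla t\cdot\nabla\varphi=s^n(c_{kl}+c'_{kl})(\varphi^{\rm end}_{l,q}-\varphi^{\rm end}_{k,q})$. The gradients of $V_k$ and $V_l$ contribute $O(s)$ on the tubes, and the zero order terms contribute $O(\eta^{1/2})$. The Cauchy--Schwarz inequality along the tubes also gives
\begin{equation}\label{linkenergy}
\sum_qs^n\sum_{k<l}c'_{kl}|\varphi_{k,q}-\varphi_{l,q}|^2\le1+o(1).
\end{equation}

By \eqref{KR}, up to an error $C\df^{1/2}+O(\eta^{1/2})+o(1)$, the residual $\int_{O_s}\nabla V\,b\nabla\varphi+(\Lambda V-f)\varphi$ equals
\[
\sum_{q\text{ regular}}s^n\Big(\frac{\mu(B)}\theta\sum_k\theta_k\varphi_{k,q}+\sum_{k<l}\big(j_{kl}+c'_{kl}(V_k-V_l)\big)(\varphi_{k,q}-\varphi_{l,q})\Big).
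\]
The first part is at most $(\sum_qs^n|\mu(B)|^2/\theta)^{1/2}$. In the second part each coefficient has norm at most $2|j_{kl}|$. By \eqref{linkenergy} this part is at most
\[
C\Big(\sum_qs^n\sum_{k<l}|j_{kl}|(|V_k-V_l|+\eta)\Big)^{1/2}.
\]
Using \eqref{KR} and passing to the limit in the Riemann sums, we bound the residual by $C\df^{1/2}+O(\eta^{1/2})+o(1)$.

Now apply Corollary~\ref{cor:res} in $O_s$, noting that $\U(O_s)\subset\U(O)$. The weak limit points of $V1_{O_s}$ lie within $O(\eta^{1/2})$ of $\overline V$, and $\U(O)$ is weakly compact. Let $s\to0$ and then $\eta\to0$.
\end{proof}

\subsection{Bundles of rods}

Put $\kappa=\frac12(n2^n)^{1-n}$, and assume $|\partial O|=0$.

\begin{lemma}\label{lem:rods}
Let the function $\alpha\ge0$, the $m\times n$ matrices $P,\xi$ and the symmetric matrix $S_0\ge0$ belong to $C_c^\infty(O\times B)$. Assume that $\supp P\subset\{\alpha>0\}$ and $\int\alpha\d y\le\kappa\tau$. Then there are systems of rods and pockets, indexed by $h\to0$, whose closed shapes are disjoint from the closed bulk shape, such that
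\[
\p_x\to n2^n\alpha\d y,\qquad\q_x\to-\big(\dv_xP+\dv_y(P\xi^T+S_0)\big)\d y,\qquad\sum_k\er_k\to\iint\frac{|P-\alpha\xi|^2}\alpha .
\]
The first two limits hold in $\|\cdot\|_*$, uniformly for almost all $x\in O$.
\end{lemma}

\begin{proof}
Let $P_d,\xi_d$ denote columns. For $c\in B$ solve $\partial_{x_d}\Phi_d=\xi_d(x,\Phi_d)$, with $\Phi_d(x,c)=c$ for large negative $x_d$. Then $\Phi_d(x,\cdot)$ is a diffeomorphism of $B$. Put
\[
\alpha_d(x,c)=\alpha(x,\Phi_d)\det\partial_c\Phi_d,\qquad p_d(x,c)=P_d(x,\Phi_d)\det\partial_c\Phi_d .
\]
For smooth $\varphi$ we have
\[
\iint P_d(\partial_{x_d}\varphi+\xi_d\cdot\nabla_y\varphi)\d y\d x=\iint p_d\,\partial_{x_d}[\varphi(x,\Phi_d)]\d c\d x .
\]
Hence $\Phi_d(x,\cdot)$ maps the measure $\partial_{x_d}p_d\d c$ to $(\partial_{x_d}P_d+\dv_y(P_d\xi_d^T))\d y$.

Let $(\zeta_i)_{i\in\Z^n}$ be a smooth partition of unity subordinate to the cubes $hi+(-h,h)^n$. For $k=(i,d,c)$, $c\in h\Z^m\cap B$, define a rod of direction $d$ by
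\begin{gather*}
\Omega_k=hi+(-h,h)^n,\qquad V_k=\Phi_d(\cdot,c),\qquad\theta_k=h^m\sup_{\Omega_k}\alpha_d(\cdot,c),\\
j_k=h^m\zeta_ip_d(\cdot,c),\qquad\beta_k=h^m\zeta_i\alpha_d(\cdot,c).
\end{gather*}
Discard the rods with $\theta_k=0$.

To choose the shapes, take $n2^n$ disjoint closed intervals in $(-r,r)$ of length $r/(n2^n)$, one for each pair $(d,i\bmod2)$. The interval $I$ defines a lane $\{z\in\square:z_l\in I\text{ for }l\ne d\}$ of volume $2\kappa\tau$. Any two lanes have a common transversal coordinate, because $n\ge3$, and so they are disjoint. For fixed $i,d$ we have $\sum_c\theta_k\le\kappa\tau+O(h)$. These rods therefore fit into their lane, with gaps between them. Almost every $x$ lies in exactly one cube of each of the $2^n$ parity classes. For $S_0=0$ the three limits now follow from the convergence of Riemann sums.

To produce $S_0$, approximate it uniformly by a finite sum $\sum_j\gamma_j\,a_j\otimes a_j$ with $0\le\gamma_j\in C_c^\infty(O\times B)$ and $a_j\in\Z^m$. This is possible by a partition of unity and rational approximation, and it changes $\dv_yS_0$ arbitrarily little in $\|\cdot\|_*$. For each $y\in h\Z^m\cap B$ add a pocket with $\Omega_k=O$ and $V_k=y$. Place these pockets in $C_r$ outside the lanes, with total volume tending to zero. Join the pockets $y$ and $y+ha_j$ with coefficient $h^{m-2}\gamma_j(x,y)$. The resulting weight of $\q_x$ at $y$ is
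\[
h^{m-1}\sum_j\big(\gamma_j(x,y-ha_j)-\gamma_j(x,y)\big)a_j=-h^m\dv_y\sum_j\gamma_j\,a_j\otimes a_j+O(h^{m+1}).
\]
A diagonal choice finishes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:5}

\subsection{Preliminaries}\label{ss:prelim}

Since $\Omega$ is Lipschitz, the flow of a smooth inward transversal field gives diffeomorphisms $\Phi_j$ of $\R^n$ that tend to the identity in $C^1$ and satisfy $\Phi_j(\overline\Omega)\subset\Omega$. Let $T_j$ be the corresponding unitary changes of variables in $L^2(\R^n)$. Then $T_j\to I$ strongly. The maps $\Phi_j$ alter Dirichlet integrals and $L^2$-norms by factors $1+o(1)$, so
\begin{equation}\label{shrink}
\sup_\omega\|R_{\Phi_j(\omega)}(\lambda)-T_jR_\omega(\lambda)T_j^*\|\to0 .
\end{equation}
Consequently, a function that belongs to $\U(O)$ for every bounded Lipschitz domain $O\supset\overline\Omega$ belongs to $\U(\Omega)$.

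To obtain \eqref{weak} for a given model, it therefore suffices to prove
\begin{equation}\label{goal}
(R_{\mathfrak M}(\lambda_k)f_k)_{k=1}^m\in\U(O)
\end{equation}
for every such $O$ and every finite set of data $f,\Lambda$. Indeed, one then takes a diagonal sequence over a countable dense set of functions and over rational $\lambda$. Below, $\varrho_\delta$ is a standard mollifier in $\R^{n+m}$.

\subsection{Proof of Theorem~\ref{th3}}

(a) Consider the countable set of formal expressions built from $1,x_1,\dots,x_n$ by sums, products, rational multiples and a unary operation $R$. Interpret $R$ as $R_j=R_{\omega_j}(1)$. Each expression $a$ then defines a function $a_j$ on $\omega_j$, with a bound $|a_j|\le M_a$ independent of $j$. Let
\[
X=\prod_a[-M_a,M_a],\qquad\iota_j=(a_j)_a:\omega_j\to X .
\]
The space $X$ is compact and metrizable. Along a subsequence, the images of Lebesgue measure under $\iota_j$ converge weakly to a measure $\m$.

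Let $\hat a$ be the coordinate functions on $X$. Then $(a_j,a'_j)\to(\hat a,\hat a')$. The algebraic relations between expressions hold on $\supp\m$, so the $\hat a$ are dense in $L^2(\m)$ by the Stone--Weierstrass theorem. Hence $\hat a\mapsto\widehat{Ra}$ extends to a self-adjoint operator $0\le R\le1$ with $R1=1$. Polynomial approximation gives
\begin{equation}\label{calc}
\big(h(R_j)(u\circ\iota_j),w\circ\iota_j\big)\to(h(R)u,w),\qquad h\in C[0,1],\quad u,w\in C(X).
\end{equation}
Put $\pi=(\hat x_1,\dots,\hat x_n)$. The measure $\pi_\#\m$ is the weak limit of $1_{\omega_j}\d x$, so it is at most $1_\Omega\d x$.

By (F2), $e^{-t\A_{\omega_j}}=h_t(R_j)$ with $h_t\in C[0,1]$, $h_t(0)=0$. Thus $h_t(R)$ preserves positivity. So does its strong limit as $t\to0$, which is the orthogonal projection onto $\overline{\operatorname{ran}R}$. This subspace is therefore a closed sublattice containing $1$, and hence equals $L^2(X,\mathcal F,\m)$ for a sub-$\sigma$-algebra $\mathcal F$. The bound $\|(1-e^{-t\A_{\omega_j}})x_i\|^2\le t|\Omega|$ passes to the limit and shows that $\pi$ is $\mathcal F$-measurable.

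On $L^2(X,\mathcal F,\m)$ the operator $\A=R^{-1}-1$ is self-adjoint and Markov. By \eqref{calc} we have \eqref{weak}. Finally, \eqref{speed} with $v=1$ follows from (F1), (F2) and \eqref{calc}: approximate $u,w$ by continuous functions supported over small neighbourhoods of $E,F$.

\smallskip
(b) Take $r=\frac18$ and $v=v_n=(\kappa\tau)^{1/2}$. Then $n2^nv^2\le1$. Apply Lemma~\ref{lem:balance}, and for small $\delta$ put, on $O\times B$,
\[
\nu'=(1-\delta)\,\nu*\varrho_\delta+\frac\delta{2|B|},\qquad P=(1-\delta)(\sigma\nu)*\varrho_\delta .
\]
Note that $\delta/2\le\int\nu'\d y\le1-\delta/2$. Choose $\chi\in C_c^\infty(O\times B;[0,1])$ equal to $1$ near $\supp(\nu*\varrho_\delta)$, and set
\[
\alpha=v^2\chi\nu',\qquad\xi=P/\alpha,\qquad S_0=(1-\delta)S*\varrho_\delta-PP^T/\alpha .
\]
Then $S_0\ge0$ by \eqref{balance} and the Cauchy--Schwarz inequality. Lemma~\ref{lem:rods} gives systems with $\sum\er_k\to0$, $\p_x\to n2^n\alpha\d y$, and
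\[
\q_x\to(1-\delta)\big((f-\Lambda y)\nu\big)*\varrho_\delta\d y=(1-\delta)(f-\Lambda y+O(\delta))\,\nu*\varrho_\delta\d y .
\]

It remains to supply the missing mass $\nu'-n2^n\alpha\ge0$. Cut $O$ into small pieces by a grid refining $h\Z^n$. On each piece the shapes are fixed, and for small $h$ the free volume of $\square$ exceeds the missing mass by at least $\delta/3$. Add many small pockets, with constant potentials distributed according to the missing mass. In this way $\p_x\to\nu'\d y$ uniformly.

The limit of $\mu_x$ now has total variation $O(\delta)$, and $\theta\ge\delta/3$. So $\df\le C\delta$ for small $h$. Also $\overline V\to\int y\nu'\d y$, and this function tends in $L^2$ to $(R_{\mathfrak M}(\lambda_k)f_k)_k$ as $\delta\to0$. Proposition~\ref{prop:sys} gives \eqref{goal}.\qed

\subsection{Proof of Theorem~\ref{th1} and Corollary~\ref{cor1}}

Assume (i). Positivity of the semigroup and the bound on the speed follow from (F1) and (F2). Multiplication by $1_{\omega_j}$ tends to the identity on the dense range of $(\A+1)^{-1}$, so $|\Omega\setminus\omega_j|\to0$. Since $R_{\omega_j}(1)1=1_{\omega_j}$, we get $\A1=0$. This proves (ii).

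Assume (ii). By (F3) and \eqref{goal}, it suffices to show that $U\in\U(O)$, where $U$ is extended by zero.

For a vector or matrix measure $g$ on $O\times B$, let $[g]$ be the $L^2$-norm of the density of the $x$-marginal of $|g|$, or $\infty$ if there is no density. For an $\R^m$-valued distribution $Z$ put
\[
\|Z\|_\tau=\inf\big\{\tau^{-1/2}[P]+|N|(O\times B)+[g]:\ Z=\dv_xP+\dv_yN+g\big\},
\]
where $P,N,g$ are measures compactly supported in $O\times B$. Mollification increases none of the three terms. Moreover,
\begin{equation}\label{moll}
[g]<\infty\quad\Longrightarrow\quad\|g-g*\varrho_\delta\|_\tau\to0\quad(\delta\to0),
\end{equation}
because $g-g(\cdot-p)=\dv\int_0^1g(\cdot-ap)\otimes p\d a$. We write $w\delta_V$ for the measure $\varphi\mapsto\int w(x)\varphi(x,V(x))\d x$.

\emph{Step 1: choice of $\tau$.} Where $\rank\sigma=n$, let $a_1$ be the least eigenvalue of the matrix $a$ from Lemma~\ref{lem:diff}, and let $\n$ be a corresponding unit eigenvector. Elsewhere put $a_1=0$ and let $\n$ be a unit vector in $\ker\sigma$. We choose $\n$ measurably. From $H=\xi a\xi^T=\sigma a^{-1}\sigma^T$ we get $a_1|\xi|^2\le\tr H$ and $|\sigma\n|^2\le a_1\tr H$. With $E=\{a_1\ge\tau\}$ it follows that
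\[
\tau\int_E|\xi|^2+\frac1\tau\int_{\Omega\setminus E}|\sigma\n|^2\le\int_\Omega\min\Big\{\frac\tau{a_1},\frac{a_1}\tau\Big\}\tr H\d x .
\]
The right-hand side tends to zero with $\tau$, by dominated convergence. Given $\eps\in(0,1)$, fix $r$ so small that this quantity and $\tau(1+\int|\sigma|^2)$ are less than $\eps^2$.

Put $(\tilde\sigma,\tilde\xi)=(\sigma,\xi)$ on $E$, and $\tilde\sigma=\tilde\xi=\sigma(I-\n\otimes\n)$ on $\Omega\setminus E$. Then $S'=S-\tilde\sigma\tilde\xi^T\nu$ is symmetric and non-negative. By \eqref{balance},
\begin{equation}\label{step1}
\big\|-\dv_x(\tilde\sigma\nu)-\dv_y(\tilde\sigma\tilde\xi^T\nu)-\dv_yS'-(f-\Lambda y)\nu\big\|_\tau<\eps .
\end{equation}
From now on $\tau$ is fixed. All further approximations can be made as accurate as we wish, and they are made in the order stated.

\emph{Step 2: the region of full rank.} A map that is approximately differentiable a.e.\ on a measurable set agrees with a $C^1$ map outside a subset of arbitrarily small measure \cite[3.1.8, 3.1.16]{Fe69}. By this and Lusin's theorem, there are disjoint compact sets $F_0\subset E$ and $F_1,\dots,F_l\subset\Omega\setminus E$, covering $\Omega$ up to small measure, such that:
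\begin{itemize}
\item $U$ is continuous on each $F_i$;
\item $U=V_0$ and $\xi=\nabla V_0$ on $F_0$, with $V_0\in C^1(\R^n;\R^m)$;
\item for $i\ge1$, $\tilde\sigma$ is uniformly close on $F_i$ to a constant matrix $\sigma_i$, and $\sigma_i\n_i=0$ for some unit vector $\n_i$.
\end{itemize}
Take disjoint small neighbourhoods $O_i\Subset O$ of the $F_i$, each a finite union of cubes.

On $O_0$ define a bulk component with potential $V_0$, with $A_0=a1_{F_0}$, and with a flux $J_0$ close in $L^2$ to $\nabla V_0A_0=\sigma1_{F_0}$. By the chain rule,
\[
-(\dv J_0)\delta_{V_0}=-\dv_x(J_0\delta_{V_0})-\dv_y(J_0\nabla V_0^T\delta_{V_0}).
\]
So \eqref{step1} remains true when its first two terms are replaced by $-(\dv J_0)\delta_{V_0}+\sum_{i\ge1}Z_i$, where
\[
Z_i=-\dv_x(\sigma_i\nu_i)-\dv_y(\sigma_i\sigma_i^T\nu_i),\qquad\nu_i=1_{F_i}\nu .
\]
Mollifying and using \eqref{moll}, we get, for small $\delta$,
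\begin{equation}\label{step2}
\Big\|-(\dv J_0)\delta_{V_0}+\sum_{i\ge1}Z_i*\varrho_\delta-\dv_y(S'*\varrho_\delta)-(f-\Lambda y)\nu\Big\|_\tau<\eps .
\end{equation}

\emph{Step 3: plates.} Fix $i\ge1$ and put $\vartheta(x,c)=(\nu_i*\varrho_\delta)(x,c+\sigma_ix)$. Then $\int\vartheta\d c\le1$, $\iint\vartheta=|F_i|$, and
\[
(Z_i*\varrho_\delta)(\varphi)=\iint\vartheta(x,c)\,\sigma_i\nabla_x[\varphi(x,c+\sigma_ix)]\d c\d x .
\]
We make three changes to this distribution, each arbitrarily small in $\|\cdot\|_\tau$.

First, approximate $\vartheta$ in $L^2(\mathrm dx;L^1(\mathrm dc))$ by $\sum_Q\zeta_Q(x)\vartheta(x_Q,c)$. Here the $Q\subset O_i$ are open cubes of a fine grid, with centres $x_Q$, and $\zeta_Q\in C_c^\infty(Q;[0,1])$. After integration by parts, the term belonging to $Q$ is
\[
-\iint\sigma_i\nabla\zeta_Q(x)\,\varphi(x,c+\sigma_ix)\,\vartheta(x_Q,c)\d c\d x .
\]

Second, replace $\vartheta(x_Q,c)\d c$ by a finite sum $\sum_cw_c\delta_c$, moving mass only a small distance. The error has the form $\dv_yN$ with $N$ small.

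Third, since $\sum_cw_c\le1$, there are disjoint open intervals $I_c\subset(0,1)$ of length $w_c$. Take $\chi_c\in C_c^\infty(I_c;[0,1])$ with integral $\overline\chi_c$ close to $w_c$, and extend it periodically. Replace $w_c$ by $\overline\chi_c$, and then by $\chi_c(\n_i\cdot x/\ell)$. The difference of the last two is $\ell\,\n_i\cdot\nabla$ of a uniformly bounded function. One integration by parts shows that this replacement costs $O(\ell)$.

For each $Q$ and $c$ now define a bulk component by
\[
\Omega_k=\{x\in Q:\n_i\cdot x/\ell\in I_c+\Z\},\quad V_k=c+\sigma_ix,\quad A_k=\zeta_Q\,\chi_c(\n_i\cdot x/\ell)I,\quad J_k=\sigma_iA_k .
\]
Because $\sigma_i\n_i=0$, we have $\dv J_k=\chi_c\,\sigma_i\nabla\zeta_Q$. So the distribution we have reached is exactly $-\sum_k(\dv J_k)\delta_{V_k}$.

The sets $\Omega_k$ are disjoint, lie in $O_i$, and have total measure close to $|F_i|$. They therefore cover most of $F_i$. The graph of $V_k$ over $\Omega_k$ lies close to the compact graph of $U|_{F_i}$, so $V_k$ is uniformly close to $U$ on $\Omega_k\cap F_i$.

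Cover the rest of $O$, up to a null set, by a bulk component with zero potential and flux. Write $V=V_k$ and $J=J_k$ on $\Omega_k$, for all the bulk components. By Step 1 and \eqref{step2} we have achieved
\[
\sum_k\er_k\le3\eps^2,\qquad\|V-U\|_{L^2(O)}\le\eps,\qquad\big\|-(\dv J)\delta_V-\dv_y(S'*\varrho_\delta)-(f-\Lambda y)\nu\big\|_\tau<\eps .
\]

\emph{Step 4: the remainder is carried by rods.} Here constants do not depend on $\eps$ or $\tau$. Moving mass along the vertical segments from $U(x)$ to $V(x)$ gives $\|(f-\Lambda y)\nu-(f-\Lambda V)\delta_V\|_\tau\le C\eps$. Let
\[
M=(-\dv J+\Lambda V-f)\delta_V,
\]
and let $M_x$ be its slices. Then $\|M-\dv_y(S'*\varrho_\delta)\|_\tau\le C\eps$. Mollify once more, at a scale so small that the mollification $M'$ of $M$ satisfies $\int\|M_x-M_x'\|_*^2\d x\le\eps^2$. This is possible by continuity of translations in $L^2$. We obtain $P,N,g,S_0\in C_c^\infty(O\times B)$, with $S_0\ge0$, such that
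\[
M'-\dv_xP-\dv_yS_0=\dv_yN+g,\qquad\tau^{-1/2}[P]+\|N\|_{L^1}+[g]\le C\eps .
\]

Choose $\psi\in C_c^\infty(O\times B)$ with $\psi\ge|P|$, $\psi>0$ on $\supp P$, and $[\psi]\le C\eps\tau^{1/2}$. Put $\overline\psi=\int\psi\d y$ and $\alpha=\kappa\tau\psi/(\overline\psi+\eta)$. For small $\eta>0$,
\[
\int\alpha\d y\le\kappa\tau,\qquad\iint\frac{|P|^2}\alpha\le\frac1{\kappa\tau}\int\overline\psi(\overline\psi+\eta)\d x\le C\eps^2 .
\]
Apply Lemma~\ref{lem:rods} to $\alpha,P,S_0$ with zero slopes, and add the resulting rods and pockets to the bulk components. The combined system has $\theta\ge\frac12$ and $\overline V=V+O(\tau)$. In the norm $\|\cdot\|_*$,
\[
\mu_x=(M_x-M'_x)+(\dv_yN+g)(x,y)\d y+O(\tau)+o(1)\qquad(h\to0).
\]
The term $\dv_yN$ has zero total mass and norm at most $\int|N|\d y$. Hence $\df\le C\eps$ for small $h$. By Proposition~\ref{prop:sys}, $\dist(U,\U(O))\le C\eps^{1/2}$. This proves (i).

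If open sets increase to $\omega$, their Neumann resolvents converge strongly to $R_\omega$, as one sees by passing to the limit in the weak formulation. So we can take $\omega_j\Subset\Omega$ smooth. Theorem~\ref{th1} is proved.

For such a set $\omega$, the resolvents for $b=1_\omega+\eta1_{\Omega\setminus\omega}$ converge strongly, as $\eta\downarrow0$, to that of $\A_\omega\oplus0$. These coefficients are a.e.\ limits of smooth ones with the same bounds. Since $|\Omega\setminus\omega_j|\to0$, this proves sufficiency in Corollary~\ref{cor1}. Necessity follows from (F1) and (F2).\qed

\subsection{Proof of Theorem~\ref{th2}}

Let $R=(\A+1)^{-1}$. We remove spurious low eigenvalues by tying the medium to a thin, well conducting frame. The parameters $L\ge1$, $r$, $b$, $s$ are chosen in this order, and $C$ depends on none of them. Here $b\in C^\infty(\R^n)$ is scalar, $0<b\le1$, and $R^b$ is the corresponding Neumann resolvent in $\Omega$ at $\lambda=1$.

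Let $O_s$ be the interior of the union of the closed cells $x_q+s\overline\square$ that meet $\Omega$. In each cell define a scalar conductivity equal to
\[
b\ \text{ in the bulk }\square\setminus C_r,\qquad1\ \text{ in the frame }C_{r/2},\qquad s^2Lr^{3-n}\ \text{ in the coating }C_r\setminus C_{r/2}.
\]
Let $R_s$ be the resolvent of this medium at $\lambda=1$. We claim that for suitable $r$ and $b$,
\begin{equation}\label{normclaim}
\limsup_{s\to0}\|R_s-R\|\le CL^{-1/2}.
\end{equation}
The theorem then follows from Lemma~\ref{lem:sieve} and \eqref{shrink}, since $T_jRT_j^*\to R$ in norm for compact $R$.

Let $\|F_s\|\le1$, $F_s\rightharpoonup F$ and $u_s=R_sF_s$. The energy and the norm of $u_s$ are at most $1$. Let $u_s'$ and $u_s''$ be the step functions formed by the cell means of $u_s$ over the bulk and over the frame. By the Poincar\'e inequality, $u_s-u_s'\to0$ in $L^2$ of the bulk and $u_s-u_s''\to0$ in $L^2$ of the frame. Their difference quotients between adjacent cells are bounded in $L^2$, and for $u_s''$ the bound depends only on $r$.

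As $\Omega$ is Lipschitz, every cell of $O_s$ is within $O(s)$ of a cell inside $\Omega$, and two cells at distance $O(s)$ are joined by a chain of $O(1)$ adjacent cells of $O_s$. Interpolating with a partition of unity and using Rellich's theorem, we get along a subsequence
\[
u_s'\to u,\quad u_s''\to w\quad\text{in }L^2(\R^n),\qquad u,w\in H^1(\Omega),\quad\|u\|\le2,\quad\|w\|_{H^1(\Omega)}\le C(r).
\]
Translating each arm of the cross by $2r$ in every transversal coordinate moves it into the bulk. Hence
\[
\|\varphi\|^2_{L^2(C_r)}\le C\|\varphi\|^2_{L^2(\square\setminus C_r)}+Cr^2\|\nabla\varphi\|^2_{L^2(\square)} .
\]
Apply this to $u_s-u_s'$ in each cell. In the limit only the coating contributes to the right-hand side. Since $|C_{r/2}|\ge\tau$, we obtain
\begin{equation}\label{uw}
\limsup_{s\to0}\|u_s-u\|^2\le C\tau/L,\qquad\|u-w\|^2\le C/L .
\end{equation}

Test the equation for $u_s$ with $\varphi+\chi(x/s)(\psi-\varphi)$. Here $\varphi,\psi$ are smooth, and $0\le\chi\le1$ is periodic, equals $1$ on the frame and $0$ on the bulk, and satisfies $|\nabla\chi|\le C/r$. In the bulk we may replace $\nabla u_s$ by $K(x/s)\nabla u_s$, at a cost $C\tau^{1/2}\|b^{1/2}\nabla\varphi\|+o(1)$, by \eqref{K}. Integration by parts shows that $K(x/s)\nabla u_s\rightharpoonup\nabla u$ in $\Omega$. Estimating the frame and the coating by the Cauchy--Schwarz inequality, we find
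\[
\Big|\int_\Omega b\nabla u\cdot\nabla\varphi+(u-F)\varphi\Big|\le C\big(\tau^{1/2}\|b^{1/2}\nabla\varphi\|+\tau^{1/2}\|\nabla\psi\|+L^{1/2}\|\varphi-\psi\|\big).
\]
By density this holds for $\varphi\in H^1(\Omega)$. Put $g=w-RF$. Then $\|g\|\le C_0$ by \eqref{uw}, and $g$ lies in a compact subset of $L^2(\Omega)$ that is independent of $b$. Taking $\varphi=R^bg$ gives
\[
|(u,g)-(F,R^bg)|\le C\big(\tau^{1/2}(1+\|\nabla\psi\|)+L^{1/2}\|R^bg-\psi\|\big).
\]

We now fix the parameters. The set $\{Rg:\|g\|\le C_0\}$ has a finite $L^{-2}$-net of smooth functions $\psi$. Choose $r$ so that $\tau^{1/2}(1+\|\nabla\psi\|)\le1/L$ for all of them. By Corollary~\ref{cor1}, choose $b$ so that $\|(R^b-R)g\|\le L^{-2}$ on the compact set above. Then $|(u-RF,w-RF)|\le C/L$. Together with \eqref{uw} this gives $\|u-RF\|\le CL^{-1/2}$. Since $RF_s\to RF$, we obtain \eqref{normclaim}.\qed

\section{Examples}\label{sec:6}

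\subsection{Interface conditions}

By (F1), Theorem~\ref{th1} covers all conservative Dirichlet forms in $L^2(\Omega)$ satisfying the inequality there with $v=1$. These include $\delta'$-interactions with non-negative coefficient on Lipschitz partitions, and degenerate operators $-\dv(a\nabla\,\cdot\,)$ with $0\le a\le I$ whose form is closable.

In the other direction, \eqref{speed} implies $\mathfrak a[u,w]=0$ for functions in the form domain whose supports are at positive distance, because then $(\cos(t\sqrt\A)u,w)=-\frac12t^2\mathfrak a[u,w]+o(t^2)$. The non-local interface operators of \cite{EK25} violate this condition. So they are not limits of Neumann Laplacians on subsets of $\Omega$, wherever the perforation is placed.

\subsection{Hidden variables}

Let $Z$ be a probability space carrying a Markov operator with form $\mathfrak z$, and let $a:Z\to[0,v_n^2]$ be measurable. On $X=\Omega\times Z$ consider the form
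\[
\int_Z\int_\Omega a(z)|\nabla_xu|^2\d x\d z+\int_\Omega\mathfrak z[u(x,\cdot),u(x,\cdot)]\d x
\]
on its maximal domain. By (F1) and Theorem~\ref{th3}, it describes a limit of Neumann problems when $n\ge3$. A finite set $Z$ gives multicomponent systems, and a coefficient $a$ vanishing on part of $Z$ gives equations with memory, as in \cite{MK06}. But $Z$ may also be a manifold of any dimension, a fractal, or the state space of an arbitrary reversible jump process.

\subsection{A model of speed one that is not a limit}

\begin{proposition}\label{prop:half}
Let $0<\theta<1$. The model with $X=\Omega$, $\m=\theta\d x$, $\pi(x)=x$ and $\A=\A_\Omega$ has speed at most $1$, but satisfies \eqref{weak} for no sequence $\omega_j$.
\end{proposition}

\begin{proof}
Suppose that $R_{\omega_j}(1)\to\theta(\A_\Omega+1)^{-1}$ weakly. Applying this to the constant $1$ gives $1_{\omega_j}\rightharpoonup\theta$. For $u\in C_c^\infty(\Omega)$ put $F=u-\Delta u$ and $u_j=R_{\omega_j}(1)F$. Then
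\[
\|u_j-u\|^2_{H^1(\omega_j)}=(F,u_j)-2\int_{\omega_j}Fu+\int_{\omega_j}(|\nabla u|^2+u^2)\to0 .
\]
Since $\dv(1_{\omega_j}\nabla u_j)$ is bounded in $L^2$, the sequence $\dv(1_{\omega_j}\nabla u)$ is precompact in $H^{-1}(\Omega)$. Take $u=x_i$ on a ball, for each $i$. Then $\nabla1_{\omega_j}$ is precompact in $H^{-1}$ of this ball, so $1_{\omega_j}\to\theta$ strongly there. This is impossible for $0<\theta<1$.
\end{proof}

\end{document}
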